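\documentclass[reqno]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem*{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newcommand{\Cs}{\mathbb C}\newcommand{\Rs}{\mathbb R}
\newcommand{\Zs}{\mathbb Z}\newcommand{\Ds}{\mathbb D}
\newcommand{\W}{\mathcal W}\newcommand{\K}{\mathcal K}
\newcommand{\Co}{\mathcal C}\newcommand{\Ro}{\mathcal R}
\newcommand{\X}{\mathcal X}\newcommand{\db}{\overline\partial}
\newcommand{\ba}{\mathbf a}\newcommand{\bb}{\mathbf b}
\newcommand{\bff}{\mathbf f}\newcommand{\bs}{\mathbf s}
\newcommand{\bD}{\mathbf D}
\renewcommand{\Re}{\operatorname{Re}}\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\sgn}{\operatorname{sgn}}

\begin{document}
\title[]{2D Toda chain: global dressing and scattering in the critical space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The dressing procedure that associates the 2D Toda chain with a commutator identity rests on the assumed
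unique solvability of a $\db$-problem. For the real chain we remove this assumption and find the exact range
of the procedure: it is a homeomorphism of the space of square integrable scattering data onto the space
$\dot H^{1/2}\times\dot H^{-1/2}$ of Cauchy data. Every solution in this space is global, and in both time
directions it converges to the solution of the linear equation given by the identity. Neither smallness nor
localization is required.
\end{abstract}
\maketitle

\section{Introduction. Commutator identity and the dressing map}

Pogrebkov~\cite{P} derived the infinite 2D Toda chain
\begin{equation}\label{toda}
 \partial_x\partial_t\phi_n=c_{n+1}-c_n,\qquad c_n=e^{\phi_n-\phi_{n-1}},\quad n\in\Zs,
\end{equation}
and its Lax pair from the identity
\[
 [A,[A^{-1},B]]=2B-ABA^{-1}-A^{-1}BA
\]
on an associative algebra. The identity means that $B_n=e^{-xA+tA^{-1}}A^{-n}BA^ne^{xA-tA^{-1}}$ obeys the
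linearization of~\eqref{toda}. The nonlinear equation then comes from a $\db$-problem with data $B_n$. Unique
solvability of this problem is a hypothesis in~\cite{P}, and the class of solutions so obtained is not
determined there. Later work, see~\cite{P2} and its references, has enlarged the list of identities and
equations. Our aim is to turn the correspondence between the linear and the nonlinear equation into a
bijection of explicit function spaces.

We use the realization that leads to real $\phi$. On functions in the upper half-plane $\Cs_+$, let $A$ be
multiplication by $z$, and let $Bf=r\bar f$, where the function $r$ is the scattering data. Then
$B_nf=r(\bar E/E)\bar f$ with $E=z^ne^{xz-t/z}$. In the coordinates $x=T+X$, $t=T-X$, and with
$\alpha=\arg z$, we have
\begin{gather*}
 r\bar E/E=r_T\chi,\qquad r_T=e^{-iT\omega}r,\qquad\chi=e^{i(n\theta+X\xi)},\\
 \theta=-2\alpha,\qquad\xi=-2(|z|-|z|^{-1})\sin\alpha,\qquad\omega=2(|z|+|z|^{-1})\sin\alpha,
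\end{gather*}
so that $\omega^2=\xi^2+16\sin^2(\theta/2)$. Continue $r_T\chi$ to the lower half-plane by
$f(\bar z)=\overline{f(z)}$. The dressing problem and the reconstruction formula are
\begin{equation}\label{dbar}
 \db\mu=r_T\chi\,\bar\mu,\qquad\mu(\infty)=1,\qquad\phi_n=\log\mu_n(0).
\end{equation}
To first order in $r$ this gives the free wave
\begin{equation}\label{free}
 \phi^0_n=-\frac2\pi\Re\int_{\Cs_+}r_T\chi\,\frac{d^2z}z .
\end{equation}

Regard $\omega$ as a Fourier multiplier on $\Zs\times\Rs$. Let $H=\dot H^{1/2}\times\dot H^{-1/2}$ be the
space of real Cauchy data $(\phi,\dot\phi)$, $\dot\phi=\partial_T\phi$, with norm given by
\[
 \|(\phi,\dot\phi)\|_H^2=\|\omega^{1/2}\phi\|_{L^2}^2+\|\omega^{-1/2}\dot\phi\|_{L^2}^2 .
\]
This is the Lorentz invariant norm of the linearized equation. Denote by $\W_0r$ the Cauchy data
of~\eqref{free} at $T=0$. The map $\W_0$ is a real-linear isomorphism of $L^2(\Cs_+)$ onto $H$. For
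\emph{test data} $r\in C_c^\infty(\Cs_+)$, denote by $\W r$ the Cauchy data at $T=0$ of the function $\phi$
in~\eqref{dbar}.

\begin{theorem}
\textup{(i)} For every $r\in L^2(\Cs_+)$ and all $n,X,T$, the $\db$-equation in~\eqref{dbar} has a solution
that is positive on the real axis. In the class specified in Lemma~\ref{Ldisc} it is unique up to a positive
factor.

\textup{(ii)} The map $\W$ extends to a homeomorphism of $L^2(\Cs_+)$ onto $H$. Both $\W$ and $\W^{-1}$ take
bounded sets to bounded sets.

\textup{(iii)} For any Cauchy data in $H$, Eq.~\eqref{toda} has a unique solution with
$(\phi,\dot\phi)\in C(\Rs;H)$. If the data are $\W r$, the solution is $(\phi,\dot\phi)(T)=\W r_T$.

\textup{(iv)} For every $r\in L^2(\Cs_+)$,
\[
 \lim_{T\to\pm\infty}\|\W r_T-\W_0r_T\|_H=0 .
\]
\end{theorem}

Thus every solution in $H$ stays bounded in $H$ and scatters, and every free wave in $H$ is the asymptote of
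exactly one solution. The dressing is the wave operator for both time directions.

A formal inverse scattering scheme for~\eqref{toda} with rapidly decreasing data was constructed by
Lipovskii and Shirokov~\cite{LS}, see also Villarroel and Ablowitz~\cite{VA}. We know of no earlier result
for~\eqref{toda} that covers the space $H$. The closest rigorous results concern two other equations. For
the defocusing Davey--Stewartson~II equation, the analog of the Theorem, with stronger Lipschitz estimates,
is due to Nachman, Regev and Tataru~\cite{NRT}. There the direct and inverse problems have the same form,
which is not so here. For KP-II, the long wave limit of~\eqref{toda}, the counterpart of $H$ is the scaling
critical space $\dot H^{-1/2,0}$. Hadac, Herr and Koch~\cite{HHK} proved scattering for small data in that
space, and Chen~\cite{Chen} recently proved scattering in $L^2$ for large localized data.

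We borrow several ideas. As in~\cite{NRT}, we estimate the $\db$-problem in negative Sobolev norms. As
in~\cite{Chen}, we test against wave packets and then upgrade weak convergence by a Plancherel type identity.
Sobolev norms were obtained by integrating conserved quantities over a spectral parameter in~\cite{KT,KVZ},
and the Miura map of KP-II was studied as a forced Burgers equation in~\cite{Pom}. What replaces smallness
and localization here is a trace formula for the B\"acklund transformations of the chain, combined with their
monotonicity in the spectral parameter.

Sec.~2 contains the linear estimates. In Sec.~3 we solve the dressing problem. In Sec.~4 we derive the trace
formula and the a priori bounds. In Sec.~5 we extend $\W$ to $L^2$ and prove (iii) and (iv) on its range. In
Sec.~6 we show that this range is $H$. Sec.~7 contains concluding remarks.

\section{Spaces of data}

We write $P=(n,X)$, $\int dP=\sum_n\int dX$, $\Omega_R=\{|n|,|X|\le R\}$, and
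\[
 D_\pm f_n=f_{n\pm1}-f_n,\qquad u=\partial_x\phi=(\dot\phi+\partial_X\phi)/2.
\]
Integrals in $z$ are over $\Cs_+$, and $\|\cdot\|$ is the norm of $L^2(\Cs_+)$. Unless stated otherwise,
constants $C$ may depend on an upper bound for the $L^2$ norms of the scattering data involved. Dependence on
a test function $f$ is written $C_f$.

The map $z\mapsto\Xi=(\theta,\xi)$ is a diffeomorphism of $\Cs_+$ onto the part $\theta\ne0$ of
$(\Rs/2\pi\Zs)\times\Rs$, and $d\Xi=2\omega|z|^{-2}d^2z$. Hence
\begin{equation}\label{planch}
 \int\Bigl|\int f\chi\,d^2z\Bigr|^2dP=2\pi^2\int|f|^2\frac{|z|^2}\omega\,d^2z .
\end{equation}
Applied to $\omega^{1/2}\phi^0+i\omega^{-1/2}\dot\phi^0$, this gives $\|\W_0r\|_H^2=8\|r\|^2$. An element of
$H$ has $\phi\in L^4$, and it is determined by $D_+\phi$ and $D_+u$.

Exponentials are measured by
\[
 Q(s)=e^s-1-s,\qquad\Gamma(s)=e^{|s|}-1 .
\]
They obey $|Q'|\le\Gamma$, $Q(s)\le|s|\Gamma(s)\le\Gamma(s)^2$, $Q(2s)\le2\Gamma(s)^2$ and
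$\min(|s|,1)^2\le CQ(s)$. We use Ozawa's inequality on the line~\cite{Oz},
\[
 \|f\|_p\le Cp^{1/2}\|f\|_2^{2/p}\|f\|_{\dot H^{1/2}}^{1-2/p},\qquad2\le p<\infty.
\]
Let $f$ be real, belong to $L^2(\Rs)$ or $L^3(\Rs)$, and have $\|f\|_{\dot H^{1/2}}\le M$. Put
$f_1=(|f|-1/2)_+$ and let $m$ be the measure of $\{f_1>0\}$. The case $p=4$ and H\"older's inequality give
$\|f_1\|_2\le Cm^{1/2}M$, and then $\|f_1\|_p\le Cp^{1/2}m^{1/p}M$. Summing the exponential series we get
\begin{equation}\label{trud}
 \int_\Rs\Gamma(kf)^j\le C(k,j,M)\int_\Rs\min(|f|,1)^j,\qquad k>0,\quad j\ge2 .
\end{equation}

For data in $H$ we have $D_+\phi\in\ell^2(\Zs;H^{1/2}(\Rs))$. By~\eqref{trud} with $j=4$, the map
$(\phi,\dot\phi)\mapsto c-1\in L^2$ is Lipschitz on bounded sets of $H$. Eq.~\eqref{toda} reads
$\ddot\phi-\partial_X^2\phi=4D_+(c-1)$, and $D_+$ maps $L^2$ into $\dot H^{-1/2}$. By the Duhamel formula,
solutions in $C(\Rs;H)$ are therefore determined by their Cauchy data. Also, a bounded pointwise limit of such
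solutions obeys~\eqref{toda}.

Let $\lambda\ne0$ be real and $\nu=|\lambda|+|\lambda|^{-1}$. For pairs $\bff=(f^+,f^-)$ of functions of $P$
we put
\[
 \|\bff\|_{p,\lambda}^p=\sum_\pm|\lambda|^{\pm1}\int|f^\pm|^p\,dP .
\]
Functions such as $Q$ and $\Gamma$ act on pairs componentwise. For pairs that also depend on $\lambda$, let
$dm$ be the measure $d\lambda\,dP$ on the first component and $\lambda^{-2}d\lambda\,dP$ on the second. Let
$\X=L^2(dm)$, so that $\|\bff\|_\X^2=\int\|\bff\|_{2,\lambda}^2\,d\lambda/|\lambda|$.

With the Cauchy data $\W_0\rho$ we associate the pair $\bb=\bb[\rho]$,
\begin{equation}\label{bdef}
 b^\pm=\frac2\pi\Re\int k^\pm\rho\chi\,d^2z,\qquad k^+=\frac{\bar z-z}{z(\lambda-z)},\qquad
 k^-=-\frac\lambda{\bar z}\,k^+ .
\end{equation}
Substitution of plane waves shows that it solves the system
\begin{equation}\label{linM}
 b_n^++b_{n+1}^-=D_+\phi_n,\qquad\partial_Xb^+=D_+(\lambda b^++\lambda^{-1}b^-+u).
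\end{equation}
The symbol of this system, i.e., of $\partial_X-\lambda D_+-\lambda^{-1}D_-$, is
\begin{equation}\label{symb}
 \sigma_\lambda=(\bar z-z)(1-\lambda/z)(1+1/(\lambda\bar z)),
\end{equation}
and does not vanish in $\Cs_+$. So~\eqref{linM} determines the Fourier transform of $\bb$ almost everywhere.

\begin{lemma}\label{Llin}
We have
\begin{equation}\label{lintr}
 \|\bb\|_{2,\lambda}^2=8|\lambda|\int\frac{|\rho|^2\Im z}{|z-\lambda|^2}\,d^2z,\qquad
 \|\bb\|_\X^2=8\pi\|\rho\|^2 .
\end{equation}
Moreover, $\|\Gamma(\bb)\|_{3,\lambda}\le C$ and $\|\Gamma(\bb)\|_{2,\lambda}\le C\|\bb\|_{2,\lambda}$, where
$C$ depends only on a bound for $\|\rho\|$.
\end{lemma}

\begin{proof}
The real part in~\eqref{bdef} couples the frequencies $\Xi$ and $-\Xi$, i.e., the points $z$ and $-1/z$. The
product of the values of $k^-/k^+$ at these points is $-\lambda^2$. Hence the cross terms in
$\|\bb\|_{2,\lambda}^2$ cancel at each frequency, and~\eqref{planch} gives~\eqref{lintr}.

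The substitution $z\to1/\bar z$, $\lambda\to1/\lambda$ preserves $d\Xi$ and interchanges the moduli of the
multipliers of the two components. So it is enough to treat $b^+$. It is the real part of a function with
Fourier transform $M\varrho$, where $\|\varrho\|_{L^2(d\Xi)}\le C\|\rho\|$ and
\[
 M^2=\frac{|z|^2\Im z}{|z-\lambda|^2(1+|z|^2)},\qquad d\Xi=\frac{4(1+|z|^2)\Im z}{|z|^4}\,d^2z .
\]
We claim that the set $\{M^2>\tau\}$ has $d\Xi$-measure at most $C\tau^{-3}\lambda^{-2}$. Put
$\kappa=\lambda^2/(1+\lambda^2)$. For $|z-\lambda|<|\lambda|/2$ we have $M^2\le C\kappa/|z-\lambda|$ and
$d\Xi\le C|z-\lambda|\,d^2z/(\lambda^2\kappa)$, which gives the claim for this part. Elsewhere
$M^2\le C\min(|\lambda|^{-1},|z|/(1+|z|^2))$. So the remaining part is empty unless
$\tau\le C/|\lambda|$. It lies in $\tau/C\le|z|\le C/\tau$ and has measure at most
$C/\tau\le C\tau^{-3}\lambda^{-2}$.

The Hausdorff--Young and H\"older inequalities in Lorentz spaces now give
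\[
 \|b^+\|_{L^3}\le C\|M\varrho\|_{L^{3/2,2}}\le C\|M\|_{L^{6,\infty}}\|\rho\|\le C|\lambda|^{-1/3}\|\rho\|.
\]
Since $|\xi|M^2\le\omega M^2\le2$, each $b_n^+$ has norm at most $C\|\rho\|$ in $\dot H^{1/2}(\Rs_X)$. It
remains to apply~\eqref{trud} with $j=2,3$.
\end{proof}

For $\bff$ with $\|\bff\|_{1,\lambda}<\infty$, let $Z$ be the solution of
\[
 \partial_XZ=\sum_\pm\lambda^{\pm1}(D_\pm Z+f^\pm)
\]
that vanishes in $\ell^1$ as $X\sgn\lambda\to-\infty$. Put $\K\bff=\bD Z=(D_+Z,D_-Z)$. In the direction
$\sgn\lambda$ the homogeneous equation generates a positive contraction semigroup on $\ell^1$. Hence $Z$
exists and is bounded in $\ell^1$, and $Z\ge0$ if $\bff\ge0$.

\begin{lemma}\label{Lpar}
With an absolute constant $C$ the following holds.

\textup{(a)} $\|\K\bff\|_{2,\lambda}\le C\|\bff\|_{6/5,\lambda}$.

\textup{(b)} Let $Y(X)\in\ell^2$ be locally absolutely continuous and tend to zero as
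$X\sgn\lambda\to-\infty$. Suppose that for some pairs $\boldsymbol\beta\ge0$ and $\bff$
\[
 |Y|\,\Bigl|\partial_XY-\sum_\pm\lambda^{\pm1}D_\pm Y\Bigr|\le
 2\sum_\pm|\lambda|^{\pm1}\bigl(\beta^\pm|Y||D_\pm Y|+(\beta^\pm Y)^2+(f^\pm)^2\bigr).
\]
Then $\|\bD Y\|_{2,\lambda}\le C\exp(C\|\boldsymbol\beta\|_{3,\lambda}^3)\|\bff\|_{2,\lambda}$.
\end{lemma}

\begin{proof}
Reversing $X$ if necessary, we take $\lambda>0$. Let $|\cdot|_p$ be the $\ell^p$ norm. We have
$\sum_nYD_\pm Y=-|D_+Y|_2^2/2$ and $|Y|_6^6\le4|Y|_2^4|D_+Y|_2^2$.

In (a), put $N=\sup_X|Z|_2^2+\|\bD Z\|_{2,\lambda}^2$. The energy identity gives
\[
 N\le C\|\bff\|_{6/5,\lambda}\Bigl(\nu\int Z^6dP\Bigr)^{1/6}\le C\|\bff\|_{6/5,\lambda}N^{1/2}.
\]
In (b), we use $|\beta Y|_2^2\le|\beta|_3^2|Y|_6^2\le\varepsilon|D_+Y|_2^2+C_\varepsilon|\beta|_3^3|Y|_2^2$ to
get
\[
 \partial_X|Y|_2^2+\frac\nu2|D_+Y|_2^2\le C\sum_\pm\lambda^{\pm1}\bigl(|\beta^\pm|_3^3|Y|_2^2+|f^\pm|_2^2\bigr),
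\]
and apply Gronwall's inequality.
\end{proof}

\section{Solvability of the dressing problem and the Lax pair}

Let $r$ be test data. By the similarity principle~\cite{Vek}, a solution $v$ of $\db v=r_T\chi\bar v$ in the
plane is an entire function times $e^g$, where $g$ is the Cauchy transform of $r_T\chi\bar v/v$. So a solution
that vanishes at infinity is zero, and by the Fredholm alternative~\eqref{dbar} is uniquely solvable. The
solution has no zeros, is smooth in $x$ and $t$, and obeys $\mu(\bar z)=\overline{\mu(z)}$. Put $h=\log\mu$
and $\zeta=\bar\mu/\mu$. Then $\db h=r_T\chi\zeta$, and for real $\lambda$
\begin{equation}\label{hreal}
 h(\lambda)=\frac2\pi\Re\int\frac{r_T\chi\zeta}{\lambda-z}\,d^2z,\qquad
 \|h\|_{\dot H^{1/2}(\Rs_\lambda)}\le C\|\nabla h\|_{L^2(\Cs)}\le C\|r\| .
\end{equation}

The Lax pair follows as in~\cite{P}. The function $\psi=E\mu$ obeys the real-linear equation
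$\db\psi=r\bar\psi$, which does not contain $n,x,t$. Write $h=h^{(1)}/z+\cdots$ at infinity and put
$u=-D_+h^{(1)}$. Then
\begin{equation}\label{lax}
 \partial_x\psi_n=\psi_{n+1}+u_n\psi_n,\qquad\partial_t\psi_n=-c_n\psi_{n-1}.
\end{equation}
Indeed, in each equation the difference of the two sides, divided by $E$, solves the $\db$-equation, is
regular at $z=0$ and vanishes at infinity. At $z=0$ Eqs.~\eqref{lax} give
\begin{equation}\label{der}
 \partial_x\phi=u=-D_+h^{(1)},\qquad\partial_t\phi=-D_-h'(0).
\end{equation}
At infinity the second of them gives $\partial_th^{(1)}=1-c$. So $\phi$ solves~\eqref{toda}.

The same principle gives a monotonicity property. For real $\kappa$ the function $z\mu_{n+1}-\kappa\mu_n$
solves the equation for $\mu_n$ and grows like $z$, so it has exactly one zero in the plane. Hence
\begin{equation}\label{mono}
 \lambda\mapsto\lambda\,\mu_{n+1}(\lambda)/\mu_n(\lambda)\quad\text{is increasing on }\Rs .
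\end{equation}

To treat general $r$ we pass to the unit disc $\Ds$ by $w=(z-i)/(z+i)$. Put
$\tilde f=f\,\overline{dz/dw}$, so that $\|\tilde f\|_{L^2(\Ds)}=\|f\|$. The equation becomes
$\db\mu=q\bar\mu$ with $q=\tilde r_T\chi$. Let $\|\cdot\|_{-s}$ be the norm dual to $H^s(\Ds)$, and let
\[
 \Co F(w)=\frac1\pi\int_\Ds\Bigl(\frac{F(w')}{w-w'}+\frac{w\overline{F(w')}}{1-w\bar w'}\Bigr)d^2w' .
\]
This is the solution of $\db v=F$ that is real and has zero mean on $\partial\Ds$. The kernel is bounded by
$|w-w'|^{-1}$. The operator maps $L^p$ into $W^{1,p}$ for $1<p<\infty$, and
$\|\Co F\|_{H^{1-s}}\le C\|F\|_{-s}$ for $0\le s<1$. The existence and uniqueness part of the next lemma
belongs to the theory of Baratchart, Borichev and Chaabi~\cite{BBC}, and the estimate is modelled on
\cite[Theorem~1.1]{NRT}. We include a proof.

\begin{lemma}\label{Ldisc}
For every $q\in L^2(\Ds)$ the equation $\hat h=\Co(q\zeta)$, $\zeta=e^{-2i\Im\hat h}$, has a unique solution
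$\hat h\in H^1(\Ds)$. For $0<s<1$ and $\|q\|_2,\|q'\|_2\le M$,
\begin{equation}\label{lip}
 \|\hat h-\hat h'\|_{H^{1-s}}+\|\zeta-\zeta'\|_{H^{1-s}}\le C(M,s)\|q-q'\|_{-s}.
\end{equation}
The solutions of $\db\mu=q\bar\mu$ that belong to $W^{1,p}(\Ds)$ for all $p<2$ and are real on $\partial\Ds$
are exactly the real multiples of $e^{\hat h}$.
\end{lemma}

\begin{proof}
We first prove~\eqref{lip} for any two solutions. The functions $\zeta,\zeta'$ are bounded in
$H^1\cap L^\infty$. By the fractional Leibniz rule they are therefore bounded multipliers of $H^\sigma$,
$0<\sigma<1$. Write $\delta=\hat h-\hat h'=\delta_0+\delta_1$, where
\[
 \delta_0=\Co((q-q')\zeta),\qquad\delta_1=\Co(q'(\zeta-\zeta')).
\]
With $p=2/s$ we have $\|\delta_0\|_p\le C\|\delta_0\|_{H^{1-s}}\le C\|q-q'\|_{-s}$. Since
$|\zeta-\zeta'|\le2|\delta|$, we can write $\db\delta_1=G\delta_1+F$ with $|G|\le2|q'|$ and
$|F|\le2|q'||\delta_0|$. Let $g=\Co G$ and $1/p_*=1/2+1/p$. The function $e^{-g}\delta_1$ is real on
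$\partial\Ds$, so
\[
 \delta_1=e^g\bigl(\Co(e^{-g}F)+\kappa\bigr),\qquad\kappa\in\Rs .
\]

By the theorem of Muckenhoupt and Wheeden~\cite{MW}, the integral operator $I_1$ with kernel $|w-w'|^{-1}$
obeys $\|vI_1f\|_p\le C\|vf\|_{p_*}$ whenever $(\operatorname{avg}v^p)^{1/p}(\operatorname{avg}
v^{-p_*'})^{1/p_*'}$ is bounded over all discs. The constant depends only on this bound and on $p$. Extend $g$
to $H^1(\Rs^2)$. For $v=|e^g|$, Trudinger's inequality on each disc gives a bound depending only on $M$ and
$p$. Hence $\|e^g\Co(e^{-g}F)\|_p\le C\|F\|_{p_*}$.

The constant $\kappa$ is fixed by the condition that $\delta_1$ has zero mean on $\partial\Ds$. There $e^g$ is
positive and has mean at least $1$. The functions $e^{\pm g}$ are bounded in every $L^k$, $k<\infty$, both on
$\Ds$ and on $\partial\Ds$. The trace theorem in $W^{1,p_1}$, $1<p_1<p_*$, thus gives
$|\kappa|\le C\|F\|_{p_*}$.

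We conclude that $\|\delta_1\|_p\le C\|\delta_0\|_p$. Then
$\|\delta_1\|_{H^{1-s}}\le C\|\delta_1\|_{W^{1,p_*}}\le C\|\delta\|_p\le C\|q-q'\|_{-s}$. Finally,
$\zeta-\zeta'=\zeta'(e^{-2i\Im\delta}-1)$ obeys the same bound. This proves~\eqref{lip} and uniqueness.

For test data, $\hat h$ equals $h$ minus a real constant. Existence for all $q$ follows by density
from~\eqref{lip}. If $\mu\not\equiv0$ is as in the last assertion, put $g=\Co(q\bar\mu/\mu)$, with the ratio
set to $1$ at zeros of $\mu$. Then $\mu e^{-g}$ is holomorphic and real on the boundary, hence a real
constant. So $g=\hat h$.
\end{proof}

This proves part (i) of the Theorem. From now on $\zeta[r]$ denotes the function $\zeta$ for $q=\tilde r\chi$,
so that time $T$ corresponds to $\zeta[r_T]$.

We now use the oscillation of $\chi$. Let $\Lambda=1+|n|+|X|+|T|$. The phase of $e^{-iT\omega}\chi$ is
$-2\Im(n\log z+xz-t/z)$. Its critical points solve the real quadratic equation $xz^2+nz+t=0$. For
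$(n,x,t)\ne0$, a root in $\Cs_+$ is simple, so the critical point is nondegenerate. If it lies in a given
compact subset of $\Cs_+$, then $|P|\le C|T|$. Stationary phase gives, for a test function $f$ and
$|T|\ge1$,
\begin{equation}\label{packet}
 \Bigl|\int f_T\chi\,d^2z\Bigr|\le\frac{C_f}{|T|}\Bigl(1+\frac{|P|}{|T|}\Bigr)^{-2}.
\end{equation}
Nondegeneracy persists if we add to the phase a linear function with gradient at most $\varepsilon_f\Lambda$.
So the planar Fourier transform of $f_T\chi$ is $O(1/\Lambda)$ in the disc of radius $\varepsilon_f\Lambda$.
Outside this disc we use its $L^2$ norm, and obtain for all $T$
\begin{equation}\label{neg}
 \|\tilde f_T\chi\|_{-s}\le C_f\Lambda^{-s},\qquad0<s<1 .
\end{equation}

\begin{lemma}\label{Ltest}
Let $f$ and $r$ be test functions and $I=\int f_T\chi(\zeta[r_T]-1)\,d^2z$. Then $I=O(1/\Lambda)$, and
$\|D_+I\|_{L^2(dP)}$ is bounded in $T$ and tends to zero as $|T|\to\infty$.
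\end{lemma}

\begin{proof}
The first claim follows from~\eqref{lip} with $q'=0$ and~\eqref{neg}, both with $s=1/2$. With $s=2/3$ they
give $\|\hat h\|_2+\|\zeta-1\|_2=O(\Lambda^{-2/3})$. Write
\[
 \zeta-1=-2i\Im\Co q-2i\Im\Co(q(\zeta-1))+O(|\hat h|^2).
\]
The last two terms contribute $O(\Lambda^{-4/3})$ to $I$. For the middle one we use~\eqref{neg} with $s=2/3$
and $\|\Co(q(\zeta-1))\|_{H^1}=O(\Lambda^{-2/3})$. These contributions tend to zero in $L^2(dP)$.

The first term contributes a sum of integrals
\[
 \iint K_\pm(\Xi,\Xi')\,e^{iP\cdot(\Xi\pm\Xi')}e^{-iT(\omega(\Xi)\pm\omega(\Xi'))}\,d\Xi\,d\Xi',
\]
where $K_\pm$ have compact support in $\{\theta,\theta'\ne0\}$ and $|K_\pm|\le C|\Xi-\Xi'|^{-1}$. Their
Fourier transforms at a frequency $k=(k_\theta,k_\xi)$ have fixed compact support and are $O(1)$ and
$O(1/|k|)$, respectively. After multiplication by the symbol $e^{ik_\theta}-1$ of $D_+$, both are bounded. For
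$k_\xi\ne0$ and fixed $\theta$, the $\xi$-derivative of $\omega(\Xi)\pm\omega(k-\Xi)$ has at most one zero. By
the Riemann--Lebesgue lemma the Fourier transforms tend to zero for almost every $k$. Dominated convergence
completes the proof.
\end{proof}

For data in $L^2$ a weaker statement holds on average. Put
\[
 \Ro[f,r]=D_+\int f\chi(\zeta[r]-1)\frac{d^2z}{(z+i)^2}
 =\frac1{2i}D_+\int_\Ds\tilde f\chi(\zeta[r]-1)\,d^2w .
\]

\begin{lemma}\label{Lavg}
For $R\ge1$ and $f,r\in L^2$ we have $\|\Ro[f,r]\|_{L^1(\Omega_R)}\le CR\|f\|$. If $f$ is a test function,
then uniformly in $T$
\[
 \|\Ro[f_T,r]-\Ro[f_T,r']\|_{L^1(\Omega_R)}\le C_fR\|r-r'\| .
\]
\end{lemma}

\begin{proof}
We first show that
\begin{equation}\label{schur}
 \int_{\Omega_R}\|\tilde f\chi\|_{-1/4}^2\,dP\le CR^{3/2}\|f\|^2,\qquad
 \int_{\Omega_R}\|\tilde fD_+\chi\|_{-3/4}^2\,dP\le CR^{1/2}\|f\|^2 .
\end{equation}
The square of $\|\cdot\|_{-s}$ is majorized by the quadratic form with kernel $C|w-w'|^{2s-2}$. Majorize the
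indicator of $\Omega_R$ by a product of Fej\'er kernels. Integration over $P$ then multiplies the kernel by a
factor $O(R^2)$, supported where $|\theta-\theta'|\le1/R$ modulo $2\pi$ and $|\xi-\xi'|\le1/R$. We apply
Schur's test.

On the Riemann sphere $\alpha$ is the longitude, and $\arctan(v/2)$ with $v=|z|-|z|^{-1}$ is the latitude. For
fixed $w$, the first restriction confines $w'$ to a $C/R$-neighbourhood of at most three meridians. The
integral of $|w-w'|^{-3/2}$ over this set is $O(R^{-1/2})$, which proves the first estimate.

In the second estimate the kernel is $|w-w'|^{-1/2}\sin\alpha\sin\alpha'$, because $|D_+\chi|=2\sin\alpha$. If
$\sin\alpha\le4/R$, its integral is $O(R^{-2})$. Otherwise $\sin\alpha'$ is comparable to $\sin\alpha$, and
the restrictions give $|v-v'|\le C(1+|v|)/(R\sin\alpha)$. Hence $|w-w'|\le C/(R\sin\alpha)$, and the integral
is $O(R^{-3/2})$. This proves~\eqref{schur}.

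The discrete Leibniz rule and~\eqref{lip} give
\begin{align*}
 |\Ro[f,r]|&\le\|\tilde fD_+\chi\|_{-3/4}\|\zeta_{n+1}-1\|_{H^{3/4}}
 +\|\tilde f\chi\|_{-1/4}\|D_+\zeta\|_{H^{1/4}}\\
 &\le C\|\tilde fD_+\chi\|_{-3/4}\|\tilde r\chi_{n+1}\|_{-1/4}
 +C\|\tilde f\chi\|_{-1/4}\|\tilde rD_+\chi\|_{-3/4}.
\end{align*}
The first claim follows from~\eqref{schur} and the Cauchy--Schwarz inequality. For a test function $f$ we have
$f_T\chi=f^*_TD_+\chi$ with $f^*=f/(\bar z/z-1)\in L^2$. The second claim follows in the same way from
$\|\zeta[r]-\zeta[r']\|_{H^{3/4}}\le C\|(\tilde r-\tilde r')\chi\|_{-1/4}$.
\end{proof}

\section{B\"acklund variables and the trace formula}

In this section $r$ and $r'$ are test data. For real $\lambda\ne0$ we define the B\"acklund variables
$\ba=(a^+,a^-)$ by
\begin{equation}\label{adef}
 a^+=D_+h(\lambda),\qquad a^-=D_-(h(\lambda)-\phi),
\end{equation}
and put $A^\pm=e^{a^\pm}-1$. We write $\ba[r]$ for their value at $T=0$, so that at time $T$ they equal
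$\ba[r_T]$. Eqs.~\eqref{lax} read $\partial_xh=\lambda A^++u$ and $\partial_th=-\lambda^{-1}A^-$. Since
$\partial_X=\partial_x-\partial_t$, we get the nonlinear version of~\eqref{linM},
\begin{equation}\label{miura}
 a_n^++a_{n+1}^-=D_+\phi_n,\qquad\partial_Xa^+=D_+(\lambda A^++\lambda^{-1}A^-+u).
\end{equation}
We also get $\partial_ta^+=-\lambda^{-1}D_+A^-$ and $\partial_xa^-=\lambda D_-A^+$. These give the
conservation law
\[
 |\lambda|\,\partial_tQ(a^+)+|\lambda|^{-1}\partial_xQ(a^-)+\sgn\lambda\,D_+(A^+_{n-1}A^-_n)=0 .
\]
So for any compactly supported Lipschitz function $\eta(P)\ge0$,
\begin{equation}\label{flux}
 \Bigl|\frac d{dT}\|\eta\,Q(\ba)\|_{1,\lambda}\Bigr|\le
 C\operatorname{Lip}(\eta)\,\|\Gamma(\ba)\|_{2,\lambda}^2 .
\end{equation}

\begin{proposition}\label{Ptrace}
The B\"acklund variables obey the trace formulas
\begin{equation}\label{trace}
 \|Q(\ba)\|_{1,\lambda}=4|\lambda|\int\frac{|r|^2\Im z}{|z-\lambda|^2}\,d^2z,\qquad
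 \int Q(\ba)\,dm=4\pi\|r\|^2,
\end{equation}
and the estimate
\begin{equation}\label{gamma}
 \|\Gamma(\ba)\|_\X^2+\sup_\lambda\|\Gamma(\ba)\|_{3,\lambda}^3\le C\|r\|^2 .
\end{equation}
\end{proposition}

\begin{proof}
Fix $\lambda$. By~\eqref{hreal}, \eqref{packet} and Lemma~\ref{Ltest}, the pair $\ba[r_T]$ is bounded in
$L^2\cap L^\infty$ uniformly in $T$. As $|T|\to\infty$, it tends to zero in $L^\infty$, and
$\ba[r_T]-\bb[r_T]$ tends to zero in $L^2$. Letting $\eta$ tend to $1$ in~\eqref{flux}, we see that
$\|Q(\ba[r_T])\|_{1,\lambda}$ does not depend on $T$. Its limit is $\|\bb[r]\|_{2,\lambda}^2/2$, and
\eqref{trace} follows from~\eqref{lintr}.

To prove~\eqref{gamma} we fix $P$ and vary $\lambda$. The function $a^+$ is $O(1/\lambda)$ at infinity and, by
\eqref{hreal}, has norm at most $C\|r\|$ in $\dot H^{1/2}(\Rs_\lambda)$. By~\eqref{trud},
\[
 \int\Gamma(3a^+)^2\,d\lambda\le C\int Q(a^+)\,d\lambda .
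\]
By~\eqref{mono}, $\log|\lambda|+a^+(\lambda)$ increases with $|\lambda|$ on each half-axis. Let
$s=a^+(\lambda_0)$ and $\kappa=\min(|s|,1)/2$. Then $|a^+|\ge|s|/2$ between $\lambda_0$ and
$\lambda_0e^{\kappa\sgn s}$. Therefore
\[
 |\lambda_0|\Gamma(s)^3\le C|\lambda_0|\kappa\,\Gamma(3s/2)^2\le C\int\Gamma(3a^+)^2\,d\lambda .
\]
The same argument applies to $a^-$ as a function of $1/\lambda$. Indeed, $a^-$ vanishes at $\lambda=0$, the
$\dot H^{1/2}$ seminorm is invariant under inversion, and
$\lambda^{-1}e^{a_n^-}=c_n\mu_{n-1}/(\lambda\mu_n)$ is increasing in $1/\lambda$ on each half-axis. Now
integrate over $P$ and use~\eqref{trace}.
\end{proof}

The uniform $L^3$ bound in~\eqref{gamma} is exactly what Lemma~\ref{Lpar} requires.

\begin{proposition}\label{Pcomp}
We have $\W r\in H$. If $\W r=\W_0\rho$, then
\begin{equation}\label{split}
 \ba[r]=\bb[\rho]+\K Q(\ba[r]).
\end{equation}
With $C$ depending only on a bound for $\|r\|$ and $\|r'\|$,
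\begin{equation}\label{bilip}
 C^{-1}\|\ba[r]-\ba[r']\|_\X\le\|\W r-\W r'\|_H\le C\|\ba[r]-\ba[r']\|_\X .
\end{equation}
In particular $\|\W r\|_H\le C\|r\|$. Conversely, with $C$ depending only on a bound for $\|\W r\|_H$,
\begin{equation}\label{proper}
 \|r\|\le C\|\W r\|_H .
\end{equation}
\end{proposition}

\begin{proof}
By~\eqref{hreal}, \eqref{der} and Lemma~\ref{Ltest}, $\phi$ tends to zero at infinity, and $D_+\phi$,
$\partial_X\phi$, $\dot\phi$ belong to $L^2$. So these three functions are represented as in~\eqref{free} by
some $\rho$ with $\omega^{1/2}\rho\in L^2$. By~\eqref{miura}, the pair $\ba-\K Q(\ba)\in L^2$
solves~\eqref{linM}. This gives~\eqref{split}. The identities~\eqref{lintr} hold for such $\rho$, since they
were obtained frequency by frequency.

Let primes refer to $r'$, and put $\boldsymbol\beta=\Gamma(\ba)+\Gamma(\ba')$. Then
$|Q(\ba)-Q(\ba')|\le\boldsymbol\beta|\ba-\ba'|$. Lemma~\ref{Lpar}(a), H\"older's inequality and~\eqref{gamma}
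give
\[
 \|\bb-\bb'\|_{2,\lambda}\le(1+C\|\boldsymbol\beta\|_{3,\lambda})\|\ba-\ba'\|_{2,\lambda}
 \le C\|\ba-\ba'\|_{2,\lambda}.
\]
Integrate the square with respect to $d\lambda/|\lambda|$. For $r'=0$ we get $\rho\in L^2$, so $\W r\in H$. For
general $r'$ we get the right inequality in~\eqref{bilip}.

Write $\K Q(\ba)=\bD Z$ and put $Y=Z-Z'$. Then
\[
 \partial_XY-\sum_\pm\lambda^{\pm1}D_\pm Y=\sum_\pm\lambda^{\pm1}\bigl(Q(a^\pm)-Q(a'^\pm)\bigr),
 \qquad\ba-\ba'=\bb-\bb'+\bD Y .
\]
Lemma~\ref{Lpar}(b) with $\bff=\bb-\bb'$ gives $\|\bD Y\|_{2,\lambda}\le C\|\bb-\bb'\|_{2,\lambda}$. This
proves the left inequality.

For~\eqref{proper} we may use only bounds on $\bb$. Put $Y=e^Z-1$, which is nonnegative because $Z\ge0$. Since
$\ba=\bb+\bD Z$, this substitution makes the equation for $Z$ linear:
\[
 \partial_XY=\sum_\pm\lambda^{\pm1}\Bigl(D_\pm Y+(e^{b^\pm}-1)D_\pm Y+Q(b^\pm)(1+Y)\Bigr).
\]
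Lemma~\ref{Lpar}(b) applies with $\boldsymbol\beta=\bff=\Gamma(\bb)$. By Lemma~\ref{Llin} it gives
$\|\bD Y\|_{2,\lambda}\le C\|\bb\|_{2,\lambda}$, with $C$ depending only on a bound for $\|\rho\|$. Since
$Z\ge0$, we have $\Gamma(\bD Z)\le|\bD Y|$. By convexity,
\[
 Q(\ba)\le\tfrac12Q(2\bb)+\tfrac12Q(2\bD Z)\le\Gamma(\bb)^2+|\bD Y|^2 .
\]
So $\|Q(\ba)\|_{1,\lambda}\le C\|\bb\|_{2,\lambda}^2$. Integration over $\lambda$, with~\eqref{trace}
and~\eqref{lintr}, gives~\eqref{proper}.
\end{proof}

\section{Large time behavior and extension of the dressing map}

The asymptotics of Lemma~\ref{Ltest} is not uniform in the data. We need the following uniform version.

\begin{proposition}\label{Pas}
Let test data $r^k$ converge to $r$ in $L^2$, and let $|T_k|\to\infty$. Then
\[
 \|\ba[r^k_{T_k}]-\bb[r_{T_k}]\|_\X\to0,\qquad\|\W r^k_{T_k}-\W_0r_{T_k}\|_H\to0 .
\]
\end{proposition}

\begin{proof}
Write $T=T_k$ and $\ba=\ba[r_T^k]$. Define $\rho^k$ by $\W r_T^k=\W_0\rho_T^k$. This sequence is bounded in
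$L^2$ by Proposition~\ref{Pcomp}. Let $f$ be a test function and $g=\int f_T\chi\,d^2z$.

\emph{Step 1: $\rho^k$ converges weakly to $r$.} By~\eqref{symb}, the function $\nu/\sigma_\lambda$ and its
derivatives are bounded on the support of $f$, uniformly in $\lambda$. Move the multiplier
$(e^{\pm i\theta}-1)/\sigma_\lambda$ onto $g$ and use~\eqref{packet}. This gives
\begin{equation}\label{Kweak}
 \Bigl|\int(\K Q(\ba))^\pm\,\bar g\,dP\Bigr|\le\frac{C_f}{\nu|T|}\|Q(\ba)\|_{1,\lambda}.
\end{equation}
By Stokes' formula,
\[
 \int_\Rs\frac{a^+\,d\lambda}{(\lambda+i)^2}=2iD_+\int\frac{r_T^k\chi\zeta}{(z+i)^2}\,d^2z .
\]
The same holds for $b^+$ with $\rho^k_T$ in place of $r^k_T\zeta$, first for test data and then by continuity
in $L^2$. So~\eqref{split} gives
\[
 D_+\int\frac{(\rho_T^k-r_T^k)\chi}{(z+i)^2}\,d^2z=\Ro[r_T^k,r_T^k]
 -\frac1{2i}\int_\Rs\frac{(\K Q(\ba))^+\,d\lambda}{(\lambda+i)^2}.
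\]
Integrate this against $\bar g\,dP$. By~\eqref{planch}, the left side becomes the integral of
$(\rho^k-r^k)\bar f$ against a fixed smooth nonvanishing weight. The last term becomes $O(1/|T|)$,
by~\eqref{Kweak} and~\eqref{trace}. It remains to treat $\Ro$.

For test functions $f^*$ and $r^*$ write
\[
 \Ro[r_T^k,r_T^k]=\Ro[r_T^k-f^*_T,r_T^k]+\bigl(\Ro[f^*_T,r_T^k]-\Ro[f^*_T,r^*_T]\bigr)+\Ro[f^*_T,r^*_T].
\]
The third term tends to zero in $L^2$ by Lemma~\ref{Ltest}, while $g$ is bounded in $L^2$. For the first two
we use Lemma~\ref{Lavg}. If $\|F\|_{L^1(\Omega_R)}\le NR$ for all $R\ge1$, then summation over $R=2^j|T|$
in~\eqref{packet} gives $|\int F\bar g\,dP|\le C_fN$. Hence
\[
 \limsup_k\Bigl|\int\Ro[r_T^k,r_T^k]\,\bar g\,dP\Bigr|\le C_f\|r-f^*\|+C_{f,f^*}\|r-r^*\| .
\]
Choosing first $f^*$ and then $r^*$ close to $r$, we see that the limit is zero.

\emph{Step 2: convergence of $\ba$.} Let $\|r-f\|\le1$ and $\bs=\bb[f_T]$. The kernels $k^\pm$ and their
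derivatives are bounded on the support of $f$, uniformly in $\lambda$. So $\sup|\bs|\le C_f/|T|$, and
\eqref{Kweak} applies to the components of $\bs$. Together with~\eqref{split}, \eqref{lintr} and Step~1 this
gives
\[
 \int\ba\,\bs\,dm\to8\pi\Re\int r\bar f\,d^2z .
\]
Integrate the identity $e^{\bs}Q(\ba-\bs)=Q(\ba)-Q(\bs)-(e^{\bs}-1)(\ba-\bs)$. Using~\eqref{trace} and the
uniform smallness of $\bs$, we find
\[
 \int Q(\ba-\bs)\,dm\to4\pi\|r\|^2+4\pi\|f\|^2-8\pi\Re\int r\bar f\,d^2z=4\pi\|r-f\|^2 .
\]
The bound~\eqref{hreal} holds also with $f_T$ in place of $r_T\zeta$. So for each $P$ the components of
$\ba-\bs$ are bounded in $\dot H^{1/2}$ as functions of $\lambda^{\pm1}$. By~\eqref{trud},
\begin{equation}\label{close}
 \limsup_k\|\ba-\bs\|_\X\le C\|r-f\| .
\end{equation}
Letting $f\to r$ proves the first assertion.

\emph{Step 3: convergence of the Cauchy data.} We have $Q(\ba)\le(|\ba-\bs|+|\bs|)\Gamma(\ba)$. By
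Lemma~\ref{Lpar}(a),
\[
 \|\K Q(\ba)\|_{2,\lambda}\le C\|\ba-\bs\|_{2,\lambda}\|\Gamma(\ba)\|_{3,\lambda}
 +C\|\bs\|_{3,\lambda}\|\Gamma(\ba)\|_{2,\lambda}.
\]
By~\eqref{lintr}, $\|\bs\|_{3,\lambda}^3\le\sup|\bs|\,\|\bs\|_{2,\lambda}^2\le C_f/|T|$ uniformly in
$\lambda$. From~\eqref{gamma} and~\eqref{close} we conclude that $\K Q(\ba)\to0$ in $\X$. Then
$\bb[\rho_T^k-r_T]\to0$ in $\X$ by~\eqref{split}, and $\rho^k\to r$ in $L^2$ by~\eqref{lintr}.
\end{proof}

We now extend the dressing map. For test data, the B\"acklund variables are expressed through the boundary
values of the function $\hat h$ of Lemma~\ref{Ldisc}:
\begin{equation}\label{form}
 a^\pm=D_\pm\hat h(\lambda)+\kappa^\pm(P).
\end{equation}
For any $r\in L^2$ there is at most one pair of this form in $\X$, because nonzero constants are not square
integrable with respect to $d(\lambda^{\pm1})$.

\begin{lemma}\label{Lloc}
Let $r^k\rightharpoonup r$ weakly in $L^2$. Let $\ba^k$ be pairs of the form~\eqref{form} for $r^k$, bounded in
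$\X$. Then they converge in $L^2$ on each set $\{1/L<|\lambda|<L\}\times\Omega_R$. The limit is the pair of the
form~\eqref{form} for $r$ that belongs to $\X$.
\end{lemma}

\begin{proof}
For each $P$, $\tilde r^k\chi\to\tilde r\chi$ in the norm $\|\cdot\|_{-1/4}$ by compactness. By~\eqref{lip},
$\hat h^k\to\hat h$ in $L^2(\partial\Ds)$, boundedly in $P$. Restricting~\eqref{form} to $|\lambda|<L$ we get
\[
 \limsup_{k,l}\,(2L)^{1/2}\|\kappa^{+,k}-\kappa^{+,l}\|_{L^2(\Omega_R)}\le2\sup_k\|\ba^k\|_\X .
\]
Since $L$ is arbitrary, $\kappa^{+,k}$ converges in $L^2(\Omega_R)$. For $\kappa^{-,k}$ we use the variable
$1/\lambda$. The limit pair lies in $\X$ by Fatou's lemma.
\end{proof}

Let test data $r^k$ converge to $r$ in $L^2$. We show that $\ba[r^k]$ converges in $\X$. In view of
Lemma~\ref{Lloc}, \eqref{gamma} and the inequality $s^2\le CQ(s)^{1/2}\Gamma(s)$, it is enough to show that
the integral of $Q(\ba[r^k])$ outside $\{1/L<|\lambda|<L\}\times\Omega_R$ is uniformly small for large $L$,
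$R$ and $k$.

For the tails in $\lambda$ this follows from the first formula in~\eqref{trace} and the convergence of $r^k$.
For the tails in $P$, fix $\varepsilon>0$. By Proposition~\ref{Pas} there are $T$ and $k_0$ such that
$\|\ba[r_T^k]-\bb[r_T]\|_\X<\varepsilon$ for all $k\ge k_0$. Let $0\le\eta\le1$ equal $1$ on $\Omega_{R/2}$ and
vanish outside $\Omega_R$, with $\operatorname{Lip}(\eta)\le C/R$. By~\eqref{flux}, \eqref{trace}
and~\eqref{gamma},
\begin{align*}
 \int(1-\eta)Q(\ba[r^k])\,dm&\le\int(1-\eta)Q(\ba[r_T^k])\,dm+C|T|/R\\
 &\le C\varepsilon+C\|(1-\eta)\bb[r_T]\|_\X+C|T|/R .
\end{align*}
The last two terms are independent of $k$ and tend to zero as $R\to\infty$.

So $\ba[r^k]$ converges in $\X$, and by~\eqref{bilip} $\W r^k$ converges in $H$. Since this holds for every
convergent sequence of test data, $\ba[\,\cdot\,]$ and $\W$ extend continuously to $L^2(\Cs_+)$. By
\eqref{gamma},
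\begin{equation}\label{Qlip}
 \int|Q(\ba[r])-Q(\ba[r'])|\,dm\le C\|\ba[r]-\ba[r']\|_\X .
\end{equation}
Relations~\eqref{bilip}, \eqref{proper}, \eqref{form}, \eqref{Qlip}, the second formula in~\eqref{trace} and
the bound on $\|\Gamma(\ba)\|_\X$ pass to the limit. So do Eqs.~\eqref{miura}, in the sense of distributions.

For every $r\in L^2$ the curve $T\mapsto\W r_T$ is continuous and bounded in $H$. It is a limit of solutions,
so by Sec.~2 it is the unique solution of~\eqref{toda} with data $\W r$. Given $|T_k|\to\infty$, choose test
data $r^k\to r$ with $\|\W r^k_{T_k}-\W r_{T_k}\|_H\to0$. Then Proposition~\ref{Pas} gives part (iv) of the
Theorem. In particular $\W$ is injective: the Cauchy data determine the solution, and its asymptote determines
$r$.

Now let $\W r^k\to\Phi$ in $H$. By~\eqref{proper} the sequence $r^k$ is bounded. Let $r$ be the weak limit of a
subsequence. By Lemma~\ref{Lloc}, $\ba[r^k]\to\ba[r]$ locally in $L^2$ along it. By~\eqref{gamma}, the
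exponentials $A^\pm$ converge locally in $L^1$. Passing to the limit in~\eqref{miura}, we see that $\Phi$ and
$\W r$ have the same $D_+\phi$ and $D_+u$. So $\Phi=\W r$, and the range of $\W$ is closed.

By injectivity, the whole sequence $r^k$ converges weakly to $r$. By~\eqref{bilip}, \eqref{Qlip}
and~\eqref{trace}, we have $\|r^k\|\to\|r\|$. So $r^k\to r$ in $L^2$, and $\W^{-1}$ is continuous on the range.

\section{Reconstruction of the scattering data}

It remains to show that the range of $\W$ contains all smooth compactly supported Cauchy data, since these are
dense in $H$. For the heat operator, nonsingularity of the direct transform for large real exponentially
decaying potentials was proved by Grinevich~\cite{Gr}. For the chain we use the minimum principle for a
Fredholm determinant.

Fix such data. At $T=0$ we have $E=z^ne^{X(z+1/z)}$, and the difference of Eqs.~\eqref{lax} is
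\begin{equation}\label{dir}
 \partial_X\psi_n-\psi_{n+1}-\psi_{n-1}=(V\psi)_n,\qquad(V\psi)_n=u_n\psi_n+(c_n-1)\psi_{n-1}.
\end{equation}
For $z\ne0$ with $\Im z\ge0$, the operator on the left has the real fundamental solution
\[
 g_z(P)=\frac{1_{X>0}}{2\pi i}\oint E(P;z')\frac{dz'}{z'}-\frac1{2\pi i}\int_{\bar z}^zE(P;z')\frac{dz'}{z'}.
\]
The second integral is over the arc of $|z'|=|z|$ that crosses the positive axis. We have
\begin{equation}\label{dg}
 \partial_zg_z=-\frac E{2\pi iz},\qquad\db g_z=\frac{\bar E}{2\pi i\bar z},
\end{equation}
and
\begin{equation}\label{gb}
 \Bigl|\frac{g_z}E\Bigr|\le\frac1{2\pi}\int_{-\pi}^\pi e^{-|X|(|z|+|z|^{-1})|\cos\beta-\cos\alpha|}\,d\beta
 \le\frac C{(1+|X|(|z|+|z|^{-1}))^{1/2}}.
\end{equation}
By this bound and the Riemann--Lebesgue lemma, $g_z/E\to0$ as $|P|\to\infty$.

Consider the equation
\begin{equation}\label{int}
 \psi=E+K\psi,\qquad K\psi=g_z*V\psi,
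\end{equation}
in $L^2(\Omega)$, where the box $\Omega$ contains the support of the data and the neighbouring sites. The
operator $K$ is Hilbert--Schmidt. The symbol of the free operator, conjugated by $E$, has at most two zeros.
So a free solution $v$ with $v/E\to0$ is zero. It follows that~\eqref{int} is equivalent to~\eqref{dir} with
the condition $\psi/E\to1$. Similarly, $\psi=K\psi$ is equivalent to~\eqref{dir} with $\psi/E\to0$.

We first solve~\eqref{int} near the boundary of $\Cs_+$. For real $z$ the function $g_z$ is supported in
$X\sgn z\ge0$, so the equation is of Volterra type and is uniquely solvable. For large $|z|$, \eqref{gb} shows
that $E^{-1}KE$ has norm $O(|z|^{-1/2})$ in $L^\infty(\Omega)$. So $1-K$ is invertible and
$\mu=\psi/E=1+O(|z|^{-1/2})$. For small $|z|$ we pass to $\psi'=e^{-\phi}\psi$. It obeys~\eqref{dir} with the
potential
\[
 (V'\psi')_n=(u_n-\partial_X\phi_n)\psi_n'+(c_{n+1}-1)\psi'_{n+1}
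\]
and has the same behavior at infinity. The same estimate shows that $1-K$ is invertible and that
$\mu=e^\phi(1+O(|z|^{1/2}))$. These statements are uniform if the data are multiplied by
$\varepsilon\in[0,1]$.

Let $\ell(\psi)=\int\bar E^{-1}V\psi\,dP$. Wherever $1-K$ is invertible, \eqref{dg} and the reality of $K$
give
\begin{equation}\label{rdef}
 \db\psi=r\bar\psi,\qquad r=\frac{\ell(\psi)}{2\pi i\bar z}.
\end{equation}
Let $d(z)=\det_2(1-K)$ be the regularized determinant. It is real and vanishes exactly where $1-K$ is not
invertible. By~\eqref{dg}, $\partial K$ and $\db K$ have rank one and $\partial\db K=0$. So where $d\ne0$,
\[
 \partial\db\log|d|=-\operatorname{tr}\bigl[(1-K)^{-1}\db K\,(1-K)^{-1}\partial K\bigr]
 =-\frac{|\ell(\psi)|^2}{4\pi^2|z|^2}\le0 .
\]

Let $d_\varepsilon$ be the determinant for the data multiplied by $\varepsilon$, so that $d_0=1$. Let
$S=\{1/L\le|z|\le L,\ \Im z\ge0\}$ with $L$ large. On $[0,1]\times\partial S$ the function $d_\varepsilon(z)$
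is continuous and has no zeros, so it is at least some $\delta>0$. If $d_\varepsilon>0$ on $S$, then
$\log d_\varepsilon$ is superharmonic, and $d_\varepsilon\ge\delta$ on $S$. The set of such $\varepsilon$ is
therefore open and closed, and it contains $\varepsilon=1$. Thus~\eqref{int} is uniquely solvable for all
$z\ne0$ with $\Im z\ge0$.

The function $r$ in~\eqref{rdef} is continuous for these $z$. For large $|z|$,
\[
 2\pi|zr|\le\Bigl|\int\bar\chi u\,dP\Bigr|+O(|z|^{-1/2}).
\]
The function $\psi'$ obeys the same $\db$-equation, so $r$ can also be computed from $V'$. For small $|z|$
this gives the same bound with $u-\partial_X\phi$ and $O(|z|^{1/2})$. Since $d^2z/|z|^2=d\Xi/(2\omega)$ and
$1/\omega$ is locally integrable in $\Xi$, we conclude that $r\in L^2(\Cs_+)$.

Finally we check that $\W r$ equals the given data. For each $P$ the function $\mu$ is continuous on the closed
disc, real on its boundary, and obeys $\db\mu=q\bar\mu\in L^2$. So $\mu-\Co(q\bar\mu)$ is a real constant, and
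$\mu\in H^1(\Ds)$. By Lemma~\ref{Ldisc}, $\mu$ is a multiple of $e^{\hat h}$. The factor is positive, since
$\mu\to1$ at $z=\infty$.

Form the pair~\eqref{adef} from $\log\mu$ and the given $\phi$. It has the form~\eqref{form}, and by~\eqref{dir}
it obeys~\eqref{miura} with the given data. Its components tend to zero as $\lambda\to\infty$ and
$\lambda\to0$, respectively. They differ from the components of $\ba[r]\in\X$ by functions of $P$ alone, which
must therefore vanish. By~\eqref{miura}, the given data and $\W r$ have the same $D_+\phi$ and $D_+u$, so they
coincide.

The range of $\W$ is thus dense and closed, and equals $H$. This completes the proof of the Theorem.

\section{Concluding remarks}

Square integrability of the scattering data is necessary and sufficient for the dressed solution to range over
$H$, and the correspondence is not limited to the time $T$. For any real measurable function $\Theta(z)$, the
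map $\W$ carries the rotation $r\mapsto e^{is\Theta}r$ to a global continuous flow on $H$ with bounded orbits.
All these flows commute. The choices $\Theta=\Im z^{\pm j}$ correspond to conjugation of $B$ by exponentials of
$A^{\pm j}$, i.e., to the higher times introduced in~\cite{P}. So the whole hierarchy acts on $H$.

We have not shown that $\W$ is Lipschitz or differentiable, and no rate is claimed in part (iv). Reality and
commutativity of the scattering data are used throughout, in particular in the similarity principle and in the
monotonicity~\eqref{mono}. Complex and matrix solutions, as well as the periodic reductions mentioned
in~\cite{P}, are not covered by this argument.

\end{document}
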